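\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tRic}{\widetilde{\rm Ric}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Singularities of the pluriclosed flow]{On the maximal existence time and the singularities of the pluriclosed flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local lower bound for smooth curves of pluriclosed metrics, under a condition on the areas of rational curves. It implies the maximal existence conjecture of Streets and Tian on every compact pluriclosed manifold, and it identifies the set where the pluriclosed flow degenerates. On non-K\"ahler surfaces we continue the flow through its singularities until it reaches the minimal model, where it exists for all time.
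\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the finite-time behaviour of the pluriclosed flow on compact complex manifolds. The K\"ahler-Ricci flow exists as long as its cohomology class stays positive \cite{TZ}, its singularities form along an analytic set \cite{CT}, and on surfaces it contracts $(-1)$-curves \cite{SW}. The existence time of the Chern-Ricci flow has a similar description \cite{TW}. These results depend on a reduction to a parabolic Monge-Amp\`ere equation. No such reduction is available for the {\em pluriclosed flow} of Streets and Tian \cite{ST1},
\begin{equation}\label{PCF}
\dot g=-\tRic+Q\,,
\end{equation}
which preserves the condition $\partial\bar\partial\omega=0$. Here $\tRic$ is the second Chern-Ricci tensor and $Q\geq0$ is quadratic in the torsion.

\medskip
Given a pluriclosed metric $\omega_0$, let $\tau^*$ be the supremum of the $t\geq 0$ such that
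$$
\omega_0-t\,\Ric(\omega_0)+\bar\partial\alpha+\partial\bar\alpha>0
$$
for some $(1,0)$-form $\alpha$. Streets and Tian conjectured that the flow starting at $\omega_0$ exists on $[0,\tau^*)$ \cite[Conjecture 5.2]{ST2}. Streets recently proved this when the manifold admits a K\"ahler metric \cite{S3}. In the non-K\"ahler case, long-time existence is known under curvature or structure assumptions, for instance in nonpositive curvature \cite{S1,LS}, on Bismut-flat manifolds and minimal surfaces of nonnegative Kodaira dimension \cite{GJS}, and on Oeljeklaus-Toma manifolds and certain fibrations (see \cite{FSV}). The missing ingredient is a lower bound $g\geq c\,\hat g$ by a fixed metric. This bound suffices to extend the flow \cite{S1}, and it is an assumption in the Calabi estimates of \cite{JS,GJS,GV}.

\medskip
We obtain such a bound locally, and for general curves of metrics. For a compact complex curve $C\subset M$ we set
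$$
A_t(C):=\frac1{2\pi}\int_C\omega(t)\,,
$$
and we let $\mu(x,t)\in(0,\infty]$ be the infimum of $A_t(C)$ over the rational curves through $x$.

\begin{theorem}\label{main}
Let $(M,\hat g)$ be a compact Hermitian manifold of complex dimension $n$. Let $g(t)$, $t\in[0,\tau)$, $\tau<\infty$, be a smooth curve of pluriclosed metrics such that
\begin{equation}\label{super}
\dot g+\tRic\geq Q\,.
\end{equation}
Then $\mu(x,t)+(n+1)t$ is nondecreasing in $t$ for every $x\in M$. If
$$
\mu(x,t_0)>(n+1)(\tau-t_0)
$$
for some $t_0\in[0,\tau)$, then there are a neighbourhood $U$ of $x$ and $c>0$ such that $g\geq c\,\hat g$ on $U\times[0,\tau)$.
\end{theorem}

The first application is the conjecture in full.

\begin{theorem}\label{ThST}
On a compact complex manifold, the maximal solution of \eqref{PCF} starting at any pluriclosed metric is defined exactly on $[0,\tau^*)$.
\end{theorem}

When $\tau<\infty$, we denote by $Z$ the {\em degeneration set}. It consists of the points having no neighbourhood $U$ such that $g\geq c\,\hat g$ on $U\times[0,\tau)$ for some $c>0$.

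\begin{theorem}\label{ThZ}
Let $g(t)$, $t\in[0,\tau)$, be a maximal solution of the pluriclosed flow on a compact manifold, with $\tau<\infty$. Then $Z$ is a nonempty analytic subset, and it is the union of the rational curves whose area tends to $0$ as $t\to\tau$.
\end{theorem}

In particular the flow exists for all time if $K_M\cdot C\geq0$ for every rational curve $C$. This covers all minimal non-K\"ahler surfaces, including those of class VII with $b_2>0$. It also covers all manifolds with $c_1=0$, which gives the existence part of the conjecture in \cite{FV}.

\medskip
On surfaces we can flow through the singularities, as expected in the programme described in \cite{S2}. The next theorem applies to every non-K\"ahler surface.

\begin{theorem}\label{Thsurf}
Let $M$ be a compact complex surface which is not birationally ruled, with a pluriclosed metric $g(0)$. There are times $0=\tau_0<\dots<\tau_k<\tau_{k+1}=\infty$, blow-downs $M=M_0\to\dots\to M_k$ of disjoint $(-1)$-curves with $M_k$ minimal, and solutions $g(t)$ of the pluriclosed flow on $M_i\times(\tau_i,\tau_{i+1})$, the first one starting at $g(0)$, such that for $1\leq i\leq k$:
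\begin{enumerate}
\item[i)] $g(t)$ extends smoothly across $t=\tau_i$ away from the contracted curves;
\item[ii)] as $t\to\tau_i$ from either side, $g(t)$ converges in the Gromov-Hausdorff sense to the same metric space, which is homeomorphic to $M_i$.
\end{enumerate}
\end{theorem}

We do not prove that the continuation is unique. In higher dimension we obtain smooth convergence outside $Z$ only under the additional assumptions of Proposition \ref{conv}.

\medskip
The formulation of Theorem \ref{main} follows that used by Gallo and Vezzoni \cite{GV} for the Calabi estimate. One works along an arbitrary curve of metrics, so that the flow enters only through $\dot g+\tRic$. In the proof we compute a heat operator on the area of holomorphic discs, and then apply the maximum principle to a quotient. The idea of varying extremal discs along a holomorphic frame is borrowed from the proof of Kobayashi's ampleness conjecture for K\"ahler manifolds \cite{OAI,Iwai}. The comparison of area with a profile is modelled on \cite{Ham,AB}, and Proposition \ref{large} is an analytic form of Mori's bend-and-break \cite{Mori}. The computation and the test function of \cite{GV} are used directly in Section \ref{applications}.

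\section{Preliminaries}
We write $\omega=\sqrt{-1}\,g_{i\bar j}dz^i\wedge d\bar z^j$ and $|X|_g^2=g_{i\bar j}X^i\bar X^j$. We denote by $\nabla$ the Chern connection and we set
$$
\begin{gathered}
T_{ij\bar k}=g_{j\bar k,i}-g_{i\bar k,j}\,,\qquad \eta_i=g^{\bar lk}T_{ki\bar l}\,,\qquad
Q_{i\bar j}=g^{\bar ba}g^{\bar lm}T_{ia\bar l}\overline{T_{jb\bar m}}\,,\\
R_{i\bar j}=-(\log\det g)_{,i\bar j}\,,\qquad
\tilde R_{i\bar j}=g^{\bar lk}\big(-g_{i\bar j,k\bar l}+g^{\bar ba}g_{i\bar b,k}g_{a\bar j,\bar l}\big)\,.
\end{gathered}
$$
The pluriclosed condition reads
\begin{equation}\label{skt}
g_{i\bar j,k\bar l}+g_{k\bar l,i\bar j}=g_{i\bar l,k\bar j}+g_{k\bar j,i\bar l}\,.
\end{equation}
Expanding both sides at a point where $g_{i\bar j}=\delta_{ij}$, one checks that it implies the identity of \cite{ST1}
\begin{equation}\label{bismut}
-\tilde R_{i\bar j}+Q_{i\bar j}=-R_{i\bar j}+\eta_{i,\bar j}+\overline{\eta_{j,\bar i}}\,.
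\end{equation}
The flow \eqref{PCF} has a unique short-time solution \cite{ST1}. By \eqref{bismut} it has the form $\omega_0-t\,\Ric(\omega_0)+\bar\partial\alpha+\partial\bar\alpha$. Hence its maximal time is at most $\tau^*$, and for every compact curve
\begin{equation}\label{linear}
A_t(C)=A_0(C)+t\,K_M\cdot C\,.
\end{equation}

\medskip
A {\em disc} is a holomorphic map $f$ from the unit disc $\D$ to $M$ with finite area
$$
A_t(f):=\frac1{2\pi}\int_\D f^*\omega(t)=\frac1\pi\int_\D|f'|_g^2\,dx\,dy\,.
$$
We set $f_r(z)=f(rz)$, and we write $\oint$ for the mean value over $\partial\D$. We shall use the following known facts. The first is \cite[Lemma 4.3.1]{MS}. The next two are forms of Gromov's compactness theorem, which holds on every compact Hermitian manifold under an area bound \cite{IS}. The last is \cite[Theorem 1.2]{For}, applied to the graph of $f$.

\begin{enumerate}
\item[(F1)] For each $t$ there are $\varepsilon_0,C_0>0$ such that $A_t(f)\leq\varepsilon_0$ implies $|f'(0)|_g^2\leq C_0A_t(f)$. In particular rational curves have area at least $\varepsilon_0$.

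\item[(F2)] Let $f_k$ be discs with $f_k(0)\to x$ and $A_t(f_k)\to a<\infty$. After passing to a subsequence, either $f_k$ converges uniformly near $0$ to a disc $f$ with $A_t(f)\leq a$, or there is a rational curve $C$ through $x$ with $A_t(C)\leq a$.

\item[(F3)] A sequence of rational curves of bounded area subconverges, as currents and in the Hausdorff sense, to a finite sum of rational curves. In particular $\mu(x,t)$ is attained when it is finite.

\item[(F4)] If $f\colon\overline\D\to M$ is continuous, and holomorphic in $\D$, then $f(z)=\Phi(z,u(z))$. Here $u\colon\overline\D\to\C^n$ is continuous and holomorphic in $\D$, the map $\Phi$ is holomorphic near the graph of $u$ in $\C\times\C^n$, and $\partial_u\Phi$ is invertible.
\end{enumerate}

\section{General Formulas}
Throughout this section $g(t)$ is an arbitrary smooth curve of pluriclosed metrics, and $t$ is fixed. We call a disc {\em regular} if $A_t(f)-A_t(f_r)=O(1-r)$ as $r\to1$.

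\begin{lemma}\label{frame}
A regular disc $f$ extends continuously to $\overline\D$, and in {\rm (F4)} the derivative $u'$ belongs to the Hardy space $H^2$. There is a holomorphic matrix $P$, continuous and invertible on $\overline\D$, with $P'\in H^2$, such that the frame
$$
V_j:=\partial_u\Phi\,(Pe_j)\,,\qquad j=1,\dots,n\,,
$$
of $f^*T^{1,0}M$ is $g$-unitary on $\partial\D$. If $f'(0)=\sum a_jV_j(0)$, then
\begin{equation}\label{dilation}
\sum_j|a_j|^2\leq\oint|f'|_g^2=\lim_{r\to1}\frac{A_t(f)-A_t(f_r)}{2(1-r)}\,.
\end{equation}
\end{lemma}
\begin{proof}
On the disc of centre $z$ and radius $1-|z|$, the map $f$ has area $O(1-|z|)$. By (F1) we get $|f'(z)|_g=O((1-|z|)^{-1/2})$, so $f$ extends continuously. The means of $|u'|^2$ over the circles $|z|=r$ increase with $r$. Their averages over $(r,1)$ are bounded, because $f$ is regular and $|u'|\leq C(1+|f'|_g)$. Hence $u'\in H^2$.

Let $H$ be the matrix of the pull-back of $g$ by $\partial_u\Phi$ along $\partial\D$. It is positive and of class $W^{1,2}$. Its Fej\'er means $H_k$ converge uniformly and are bounded in $W^{1,2}$. By the matrix Fej\'er-Riesz theorem \cite{RR} there are matrices $P_k$, holomorphic and invertible near $\overline\D$, with $P_k^*H_kP_k=I$ on $\partial\D$. The maximum principle bounds $P_k^{\pm1}$ uniformly. The matrix $Y_k=P_k^{-1}\partial_\theta P_k$ has only positive Fourier modes, and
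$$
Y_k+Y_k^*=-P_k^*(\partial_\theta H_k)P_k\,.
$$
Thus $P_k'$ is bounded in $H^2$, and a subsequence of $P_k$ converges uniformly to the required $P$.

Finally, $f'=\sum h_jV_j$ with $h_j\in H^2$, and $|h_j(0)|^2\leq\oint|h_j|^2$ gives \eqref{dilation}.
\end{proof}

The frame can be changed by any constant unitary matrix. Given a finite Blaschke product $b$ and $W=bV_j$, we consider for small $w\in\C$ the discs
$$
f^w(z):=\Phi\big(z,u(z)+w\,b(z)P(z)e_j\big)\,,
$$
whose variation field is $W$. Their area is a smooth function of $w$, and we set
$$
L(W):=\partial_w\partial_{\bar w}A_t(f^w)|_{w=0}\,.
$$
The next result is a heat equation for the area.

\begin{prop}\label{heat}
For a regular disc $f$ we have $L(bV_j)=L(V_j)+\deg b$ and
$$
\partial_tA_t(f)-\sum_{j=1}^nL(V_j)=\frac1\pi\int_\D(\dot g+\tRic-Q)(f',\overline{f'})\,dx\,dy\,.
$$
\end{prop}
\begin{proof}
Let $h$ be the pull-back of $g$ by $(z,w)\mapsto f^w(z)$. It satisfies \eqref{skt}, so at $w=0$
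$$
h_{z\bar z,w\bar w}=\Re\,\partial_{\bar z}\big(2h_{z\bar w,w}-h_{w\bar w,z}\big)
=\Re\,\partial_{\bar z}\big(\partial_z|W|_g^2+2T(W,f',\overline W)\big)\,.
$$
We use Stokes' formula $\frac1\pi\int_\D\partial_{\bar z}v=\oint zv$, first on $|z|<r$ and then letting $r\to1$. The limit is legitimate because the boundary terms are affine in $u'$ and $P'$, with continuous coefficients. We get
$$
L(W)=\Re\oint z\big(\partial_z|W|_g^2+2T(W,f',\overline W)\big)\,.
$$
On $\partial\D$ we have $|b|=|V_j|_g=1$, and $\oint zb'\bar b=\deg b$. This gives the first formula.

The Gram matrix $\Theta$ of the frame equals $I$ on $\partial\D$. Therefore on $\partial\D$
$$
\sum_j\partial_z|V_j|_g^2=\partial_z\log\det\Theta\,,\qquad \sum_jT(V_j,f',\overline V_j)=\eta(f')\,.
$$
Using Stokes' formula again,
$$
\sum_jL(V_j)=\frac1\pi\int_\D\Big(\partial_z\partial_{\bar z}\log\det\Theta+2\Re\,\partial_{\bar z}\big(\eta(f')\big)\Big)\,dx\,dy\,.
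$$
Since the frame is holomorphic, $\partial_z\partial_{\bar z}\log\det\Theta=-\Ric(f',\overline{f'})$, and \eqref{bismut} concludes the proof.
\end{proof}

\section{General Estimates}
From now on we assume \eqref{super}, so that for every regular disc
\begin{equation}\label{heatineq}
\partial_tA_t(f)\geq\sum_jL(V_j)\,.
\end{equation}
We fix holomorphic coordinates centred at a point $x$, and $|\cdot|$ denotes their Euclidean norm. If $f(0)$ lies in the chart and $f=\sum c_kz^k$ near $0$, we set
$$
N(f):=\sum_{k\geq1}\frac{|c_k|^2}{k!}\geq|f'(0)|^2\,.
$$
By Cauchy's estimates, $N$ is finite and continuous under uniform convergence near $0$. We first bound the area of the discs for which $N$ is large.

\begin{prop}\label{large}
Let $0<a<\mu(x,t_0)$. There are a neighbourhood $U$ of $x$ and $N_0>0$ such that for $t\in[t_0,\tau)$
$$
A_t(f)\geq a-(n+1)(t-t_0)
$$
whenever $f(0)\in U$ and $N(f)\geq N_0$. Moreover $\mu(\cdot,t)\geq a-(n+1)(t-t_0)$ on $U$.
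\end{prop}
\begin{proof}
By (F2) we can choose $U$ and $N_0$ so that $f(0)\in U$ and $N(f)\geq N_0/2$ imply $A_{t_0}(f)\geq a$. We also note the following.

\smallskip
\noindent $(*)$ A rational curve $C$ through $y\in U$ contains a disc $f$ with $f(0)=y$, $N(f)\geq N_0$ and $A_t(f)<A_t(C)$.

\smallskip
\noindent Indeed, if $\nu\colon\PP^1\to C$ is the normalization and $\nu(0)=y$, we take $f(z)=\nu(\lambda z)$ with $\lambda$ large. By $(*)$ the second assertion follows from the first.

Let $\psi$ be smooth and nondecreasing, equal to $0$ on $[0,N_0/2]$ and to $a$ on $[N_0,\infty)$. Fix $y\in U$ and $\delta>0$. For discs with $f(0)=y$ let
$$
F(f,t):=A_t(f)-\psi(N(f))+(n+1+\delta)(t-t_0)+\delta\,.
$$
It is enough to prove that $F>0$. Otherwise, let $t_1$ be the infimum of the times $t\geq t_0$ at which $F\leq0$ for some disc. Such discs have area at most $a$, and $F(\cdot,t_0)\geq\delta$. Hence $t_1>t_0$ and $\inf F(\cdot,t_1)=0$.

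Apply (F2) to a minimizing sequence. In the second alternative, $(*)$ would give a disc with $F(\cdot,t_1)<0$. So there is a disc $f$ with $F(f,t_1)=0$, and then $\partial_tF(f,t_1)\leq0$. The inequality $F(f_r,t_1)\geq0$ shows that $f$ is regular.

Take the frame of Lemma \ref{frame} at time $t_1$. If $W$ has Taylor coefficients $W_k$, the first variation of $N$ is
$$
\ell(W):=\partial_wN(f^w)|_{w=0}=\sum_{k\geq1}\frac{\langle W_k,c_k\rangle}{k!}\,.
$$
After a unitary change of frame, $\ell(zV_j)=0$ for $j\geq2$. There is also a Blaschke product $b$ of degree at most one with $\ell(zbV_1)=0$. If $\ell(zV_1)=0$ we take $b=1$. If not, the function
$$
\lambda\mapsto\ell\Big(z\,\frac{z-\lambda}{1-\bar\lambda z}\,V_1\Big)
$$
is continuous on $\overline\D$ and equals $-\lambda\,\ell(zV_1)$ on $\partial\D$, so it has a zero in $\D$.

The variations $zbV_1,zV_2,\dots,zV_n$ fix the centre $y$. Along each of them $N(f^w)$ is subharmonic and has a critical point at $w=0$, so $\partial_w\partial_{\bar w}\psi(N(f^w))\geq0$ there. Since $f$ is a minimum, $L\geq0$ on these variations. Proposition \ref{heat} gives $\sum L(V_j)\geq-(n+1)$. By \eqref{heatineq} we get $\partial_tF(f,t_1)\geq\delta$, a contradiction.
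\end{proof}

Next we construct a barrier for small discs. Let $U=\{|y|<1\}$ be a coordinate ball which is relatively compact in its chart. For a disc with $f(0)\in U$ we set
$$
X=f'(0)\,,\qquad\chi=1-|f(0)|^2\,,\qquad B(f):=\chi\,|X|^2(\chi+|X|)^m\,,\qquad m:=16n^2\,.
$$

\begin{prop}\label{small}
Let $R>0$. Assume that $f$ minimizes $A_t/B$ among the discs with $f(0)\in U$ and $0<|X|<R$. Then $\partial_tA_t(f)>0$.
\end{prop}
\begin{proof}
Let $A=A_t(f)$ and $s=|X|/\chi$. We have $\log B=\varphi(\log\chi,\log|X|^2)$, where
$$
\varphi(\alpha,\beta)=\alpha+\beta+m\log(e^\alpha+e^{\beta/2})
$$
is convex and
$$
0<\varphi_\alpha\leq m+1\,,\qquad\varphi_\beta=p:=1+\frac m2\,\frac s{1+s}\,.
$$
By minimality and convexity, each of our variations satisfies at $w=0$
\begin{equation}\label{second}
\frac{L(W)}A\geq\frac{\partial_w\partial_{\bar w}B}B\geq|\partial_w\log B|^2+\varphi_\alpha\,\partial_w\partial_{\bar w}\log\chi+p\,\partial_w\partial_{\bar w}\log|X|^2\,,
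\end{equation}
provided $f$ is regular. This is the case because
$$
A-A_t(f_r)\leq A\Big(1-\frac{B(f_r)}{B(f)}\Big)=2pA(1-r)+o(1-r)\,.
$$
Choose the frame so that $V_1(0)$ is proportional to $X$, and set
$$
q_j:=pA\,\frac{|V_j(0)|^2}{|X|^2}\,.
$$
The last inequality and \eqref{dilation} give $q_1\geq1$.

For $W=zV_j$ the centre is fixed and $X$ becomes $X+wV_j(0)$. Write $V_j(0)=v^{\parallel}+v^\perp$, with $v^\parallel$ proportional to $X$ and $v^\perp$ orthogonal to it. The right-hand side of \eqref{second} equals $(p^2|v^\parallel|^2+p|v^\perp|^2)/|X|^2$. Since $L(zV_j)=L(V_j)+1$ and $p\geq1$, we obtain
\begin{equation}\label{gain}
L(V_1)\geq pq_1-1\geq\frac m2\,\frac s{1+s}\,,\qquad L(V_j)\geq q_j-1\,.
\end{equation}

For $W=V_j$ the function $\log|X|^2$ is subharmonic in $w$, while $\partial_w\partial_{\bar w}\log\chi\geq-|V_j(0)|^2/\chi^2$. Thus \eqref{second} gives
\begin{equation}\label{loss}
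L(V_j)\geq-(m+1)s^2q_j\,.
\end{equation}
If $q_j\geq1$, then $L(V_j)\geq0$ by \eqref{gain}. If $q_j<1$, we use both \eqref{gain} and \eqref{loss}. In either case
$$
L(V_j)\geq-\min\{1,(m+1)s^2\}\geq-2\sqrt{m+1}\,\frac s{1+s}\,.
$$
Using this for $j\geq2$, we conclude from \eqref{heatineq} that
$$
\partial_tA_t(f)\geq\Big(\frac m2-2(n-1)\sqrt{m+1}\Big)\frac s{1+s}>0\,,
$$
since $2(n-1)(4n+1)<8n^2$.
\end{proof}

\section{Proof of Theorem \ref{main}}
We apply the maximum principle to the quotient $A_t/B$ on the space of discs. Proposition \ref{large} provides the boundary condition.

\begin{proof}[Proof of Theorem $\ref{main}$]
Monotonicity follows from Proposition \ref{large} by letting $a\to\mu(x,t_0)$.

Assume now that $\mu(x,t_0)>(n+1)(\tau-t_0)$. We apply Proposition \ref{large}, shrink the neighbourhood and rescale the coordinates. This gives a ball $U=\{|y|<1\}$ centred at $x$ and constants $a,R>0$ such that, for all $t\in[t_0,\tau)$,
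\begin{equation}\label{bdry}
\mu(\cdot,t)\geq a\ \mbox{ on }U\,,\qquad A_t(f)\geq a\ \mbox{ if }f(0)\in U\mbox{ and }|f'(0)|\geq R\,.
\end{equation}
Let $\mathcal D$ be the set of discs with $f(0)\in U$ and $0<|X|\leq R$, and let
$$
\varepsilon(t):=\inf_{\mathcal D}\frac{A_t}{B}\,,\qquad\varepsilon_1:=\frac a{R^2(1+R)^m}\,.
$$
By (F1), for each $t$ there is $c_t>0$ such that $A_t(f)\geq c_t|X|^2$ on $\mathcal D$. Hence $\varepsilon(t)>0$. The function $\varepsilon$ is continuous because $g(t)$ is.

\smallskip
We claim that if $\varepsilon(t)<\varepsilon_1$, then the infimum is attained by a disc with $|X|<R$. Let $f_k$ be a minimizing sequence, so that $\limsup A_t(f_k)<a$. The inequality
$$
\frac{A_t(f_k)}{B(f_k)}\geq\frac{c_t}{\chi_k(1+R)^m}
$$
keeps $\chi_k$ away from $0$. We may therefore assume that $f_k(0)\to y\in U$ and $X_k\to X$.

Suppose that $X=0$, and pass to a subsequence with $X_k/|X_k|\to e$. Then $A_t(f_k)\to0$, and by (F1) the $f_k$ converge locally uniformly to the constant $y$. On $|z|<r<1$ we can thus compare $g$ with the constant metric $g(y)$. The sub-mean value inequality gives
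$$
A_t(f_k)\geq(r^2-o(1))\,|X_k|^2_{g(y)}\,.
$$
Hence $|e|^2_{g(y)}\leq\varepsilon(t)\chi^{m+1}$, where $\chi=1-|y|^2$. On the other hand, for small $\lambda>0$ the linear disc $z\mapsto y+\lambda ze$ has
\begin{equation}\label{lineardisc}
A_t=\lambda^2|e|^2_{g(y)}+O(\lambda^4)\,,\qquad B\geq\lambda^2\chi^{m+1}+m\lambda^3\chi^m\,.
\end{equation}
Its quotient is then less than $\varepsilon(t)$, which is absurd.

So $X\neq0$. By \eqref{bdry} the first alternative of (F2) holds, and the limit disc is a minimizer with $|X|<R$. This proves the claim.

\smallskip
Fix $t>t_0$ and let $t_1$ be a minimum point of $\varepsilon$ on $[t_0,t]$. If $t_1>t_0$ and $\varepsilon(t_1)<\varepsilon_1$, the claim and Proposition \ref{small} show that $\varepsilon<\varepsilon(t_1)$ just before $t_1$, a contradiction. Therefore $\varepsilon(t)\geq\min\{\varepsilon(t_0),\varepsilon_1\}$. Letting $\lambda\to0$ in \eqref{lineardisc} we get
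$$
|e|^2_{g(y,t)}\geq\min\{\varepsilon(t_0),\varepsilon_1\}\,(1-|y|^2)^{m+1}
$$
for every unit vector $e$, every $y\in U$ and every $t\in[t_0,\tau)$. On $[0,t_0]$ the bound is obvious.
\end{proof}

\section{Applications to the pluriclosed flow}\label{applications}
Here we prove Theorems \ref{ThST} and \ref{ThZ}. Let $g(t)$ solve the pluriclosed flow on a finite interval $[0,\tau)$, and let $\square=\partial_t-g^{\bar lk}\partial_k\partial_{\bar l}$. For a section $\sigma$ of a holomorphic bundle with Hermitian metrics $h(t)$ we have the Bochner formula
\begin{equation}\label{bochner}
\begin{aligned}
\square|\sigma|^2=&-|\nabla\sigma|^2-|\bar\nabla\sigma|^2+2\Re\langle\dot\sigma-g^{\bar lk}\nabla_k\nabla_{\bar l}\sigma,\sigma\rangle\\
&+(\dot h+\tRic(h))(\sigma,\bar\sigma)\,,
\end{aligned}
\end{equation}
where $\tRic(h)$ is the $g$-trace of the curvature of $h$.

We recall a construction from \cite{S1,JS,GJS}. Choose any $(2,0)$-form $\beta(0)$ and evolve it by
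$$
\dot\beta_{ij}=\eta_{j,i}-\eta_{i,j}=g^{\bar lk}\nabla_kT_{ij\bar l}\,.
$$
The second equality is the traced first Bianchi identity. By \eqref{bismut} the tensor $T^0_{ij\bar k}:=T_{ij\bar k}-\beta_{ij,\bar k}$ is independent of $t$. We give $\mathcal E=T^{1,0}M\oplus\Lambda^{1,0}M$ the holomorphic structure and the metric
$$
\bar\partial_{\bar k}(X,\alpha)=(X^i_{,\bar k}\,,\ \alpha_{j,\bar k}+T^0_{ij\bar k}X^i)\,,\qquad
|(X,\alpha)|_G^2=|X|_g^2+|\alpha_j-\beta_{ij}X^i|_g^2\,.
$$
The subbundle $\Lambda^{1,0}M$ has second fundamental form $T$, and the Gauss-Codazzi equations turn the evolution of $(g,\beta)$ into
\begin{equation}\label{HYM}
\dot G+\tRic(G)=0\,.
\end{equation}
Note that $\det G$ is constant, and that a bound on $G$ amounts to bounds on $g$, $g^{-1}$ and $\beta$.

The next lemma is a local form of the Calabi estimate of \cite{JS,GJS}. We prove it with the test function of \cite{GV}, which goes back to \cite{ShW}.

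\begin{lemma}\label{calabi}
Assume that $G$ is bounded on $U\times[0,\tau)$, where $U$ is open. Then all derivatives of $g$ and $\beta$ are bounded on compact subsets of $U$, uniformly in time. The bounds depend on the solution only through $\tau$, the bound on $G$ and the initial data on $U$. The initial data are not needed on $[\delta,\tau)$, $\delta>0$.
\end{lemma}
\begin{proof}
We work on a ball, in a holomorphic frame of $\mathcal E$ containing the $dz^j$. Let $\Psi$ be the connection form of $G$ and let $S=|\Psi|^2_{g,G}$. Since $g^{-1}$ is a block of $G$, we have $|T|+|\partial g|\leq CS^{1/2}$. As in \cite[Proposition 3.2]{GV}, equation \eqref{HYM} and the second Bianchi identity give, in a unitary frame,
$$
\dot\Psi_i-\nabla_k\nabla_{\bar k}\Psi_i=T_{ki\bar p}\nabla_{\bar k}\Psi_p\,.
$$
Let $Y_{\bar kp}=\overline{T_{ki\bar p}}\,\Psi_i$. For $\sigma=\Psi$ the last term of \eqref{bochner} is $-|Y|^2$, so
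$$
\square S=-|\nabla\Psi|^2-|\bar\nabla\Psi-Y|^2\,.
$$
Also $|\nabla S|\leq S^{1/2}(|\nabla\Psi|+|\bar\nabla\Psi-Y|)+CS^{3/2}$. Hence for a cutoff function $\zeta$, which may depend on time,
$$
\square(\zeta^2S)\leq C(S+\zeta S^{3/2})\,.
$$
The trace $v$ of the matrix $G$ satisfies $\square v\leq-S/K$ and $|\nabla v|^2\leq KS$ for some $K$. Fix $a\geq\max\{8K^2,2\sup v\}$ and consider
$$
H:=\frac{\zeta^2S}{a-v}+\Lambda v\,.
$$
At an interior maximum point with $t>0$, the gradient of the quotient equals $-\Lambda\nabla v$. At that point
$$
0\leq\square H\leq\frac{2C}a(S+\zeta S^{3/2})-\frac{\zeta^2S^2}{Ka^2}+\frac{4\Lambda K}aS-\frac\Lambda KS
\leq\Big(\frac{2C}a+KC^2-\frac\Lambda{2K}\Big)S\,.
$$
For large $\Lambda$ this forces $S=0$ there. So $H$ is bounded, and $\partial g$ is locally bounded. Now $\square g_{i\bar j}$ is quadratic in the first derivatives of $g$. The Krylov-Safonov, $L^p$ and Schauder estimates bound all derivatives of $g$. Applied to \eqref{HYM}, they bound those of $G$ and $\beta$ as well.
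\end{proof}

\begin{prop}\label{conv}
Assume that on a neighbourhood of $Z$ the form $\partial\omega_0$ is $\bar\partial$-exact and $K_M^{-1}$ has a metric of semipositive curvature. Choose $\beta(0)$ so that $T^0=0$ near $Z$. Then $|\beta|_g$ is bounded on $M\times[0,\tau)$, and on $M\setminus Z$ the pair $(g,\beta)$ converges locally smoothly as $t\to\tau$, the limit of $g$ being a metric.
\end{prop}
\begin{proof}
We may choose $\hat g$ with $\Ric(\hat g)\geq0$ near $Z$. Let $\hat S$ be the squared norm of $\nabla-\hat\nabla$, computed with $\hat g$ on the upper index and with $g$ on the lower ones. By \cite[Lemmas 3.4 and 3.5]{GV},
\begin{equation}\label{traces}
\square\,\tr_g\hat g\leq-\hat S+C(\tr_g\hat g)^2\,,\qquad
\square\log\frac{\det g}{\det\hat g}=|T|_g^2-\tr_g\Ric(\hat g)\,.
\end{equation}
Let $\zeta$ be a cutoff function with compact support in $M\setminus Z$, equal to $1$ on the support of $T^0$. On the support of $\zeta$ we have $g\geq c\,\hat g$. There $|\nabla\tr_g\hat g|_g\leq C\hat S^{1/2}$ and $|\nabla T^0|_g\leq C(1+\hat S^{1/2})$. Since $\bar\nabla\beta=T-T^0$ and $Q\geq0$, formulas \eqref{traces} and \eqref{bochner} give on all of $M$
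$$
\square(2\zeta^2\tr_g\hat g)\leq-\zeta^2\hat S+C\,,\qquad
\square|\beta|_g^2\leq-\tfrac12|T|_g^2+\zeta^2\hat S+C(1+|\beta|_g^2)\,.
$$
By the maximum principle $F:=|\beta|_g^2+2\zeta^2\tr_g\hat g$ is bounded. Since $\tr_g\Ric(\hat g)\geq-C$, we then have
$$
\square\Big(\log\frac{\det g}{\det\hat g}+2F\Big)\leq C\,.
$$
Thus $\det g\leq C\det\hat g$, and $G$ is bounded on compact subsets of $M\setminus Z$. We conclude by Lemma \ref{calabi}.
\end{proof}

If $Z=\emptyset$ the assumptions are empty, and we recover the criterion of \cite{S1}: the flow extends past $\tau$.

\begin{proof}[Proof of Theorem $\ref{ThST}$]
Suppose that the maximal time satisfies $\tau<\tau^*$. By the definition of $\tau^*$ there is $t'>\tau$ such that $A_0(C)+t'K_M\cdot C>0$ for every compact curve $C$. By \eqref{linear},
$$
A_t(C)\geq(1-\tau/t')A_0(C)\qquad\mbox{for all }t<\tau\,.
$$
Together with (F1), this bounds $\mu$ from below by a positive constant. Theorem \ref{main}, with $t_0$ close to $\tau$, gives $Z=\emptyset$. So the flow extends, a contradiction.
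\end{proof}

\begin{proof}[Proof of Theorem $\ref{ThZ}$]
We have just seen that $Z\neq\emptyset$. Define $A_\tau$ by \eqref{linear}, so that $A_\tau\geq0$ on all curves. Every curve with $A_\tau=0$ is clearly contained in $Z$.

Conversely, let $x\in Z$. By Theorem \ref{main}, $\mu(x,t)\leq(n+1)(\tau-t)$ for every $t$. Let $C_t$ realize $\mu(x,t)$. For $s\in(t,\tau)$, monotonicity gives
$$
A_s(C_t)\geq\mu(x,s)\geq A_t(C_t)-(n+1)(s-t)\,.
$$
By \eqref{linear} this means $-K_M\cdot C_t\leq n+1$, and so $A_0(C_t)\leq(n+1)\tau$. By (F3), along a sequence $t\to\tau$ the $C_t$ converge to a sum of rational curves which contains $x$ and has $A_\tau=0$. Each component has $A_\tau\geq0$, hence $A_\tau=0$. Thus $x$ lies on a rational curve with
\begin{equation}\label{null}
A_\tau=0\,,\qquad A_0\leq(n+1)\tau\,.
\end{equation}

For analyticity we use the Barlet space of compact $1$-cycles, in which closed sets of bounded area are compact \cite{BM}. On this space $K_M\cdot C$ is locally constant. The function $A_\tau\geq0$ is continuous, and it is harmonic along holomorphic discs because $\partial\bar\partial\omega_0=0$. By the minimum principle its zero set is open. On that set $A_0=-\tau K_M\cdot C$ is locally constant. So the cycles satisfying \eqref{null} form a compact complex space. The union of their supports is $Z$, which is analytic by Remmert's theorem.
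\end{proof}

\section{Flowing through singularities on surfaces}
In this section we prove Theorem \ref{Thsurf}. Let $M$ be a surface which is not birationally ruled.

An irreducible curve with $K_M\cdot C<0$ is a $(-1)$-curve. Indeed, $C^2\geq0$ would make $M$ birationally ruled \cite{BHPV}, and if $C^2<0$ we use adjunction. Two distinct $(-1)$-curves are disjoint, since otherwise contracting one of them would produce a curve with $C^2\geq0$ and $K\cdot C<0$. By \eqref{linear} and Theorem \ref{ThZ}, the maximal time $\tau$ is finite exactly when $M$ is not minimal. In that case $Z$ is a disjoint union of $(-1)$-curves whose areas tend to $0$.

Assume $\tau<\infty$, and let $M\to M'$ be the contraction of $Z$. To simplify the notation we suppose that $Z$ is a single curve $E$. In general one argues near each component in the same way.

A neighbourhood $\tilde U$ of $E$ is the blow-up of a ball $U\subset\C^2$ at $0$. We have $H^1(\tilde U,K_{\tilde U})=0$, and $K_{\tilde U}^{-1}$ is the pull-back of $\mathcal O_{\PP^1}(1)$. So Proposition \ref{conv} applies. After shrinking and rescaling, $U=\{r<1\}$ with $r=|z|$, and $T^0=0$ near the closure of $\tilde U$. Let $g_e$ be the Euclidean metric and let $\xi=z^1\partial_1+z^2\partial_2$. The use of $\xi$ below is taken from Song and Weinkove \cite{SW}.

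\begin{lemma}\label{fields}
On $(\tilde U\setminus E)\times[0,\tau)$ we have
$$
C^{-1}g_e\leq g\leq Cr^{-2}g_e\,,\qquad|\xi|_g^2\leq Cr\,.
$$
Moreover, the diameter of $(E,g(t))$ tends to $0$.
\end{lemma}
\begin{proof}
On $\tilde U$ the splitting of $\mathcal E$ is holomorphic. The field $\xi$ vanishes along $E$, and $\partial_j$ has a simple pole there. Hence $dz^j$, $z^i\partial_j$ and $\xi\otimes\partial_j$ are holomorphic sections of $\mathcal E$ or $\mathcal E^{\otimes2}$. By \eqref{bochner} and \eqref{HYM} their squared $G$-norms are subsolutions of $\square$. They are bounded on $\partial\tilde U$, and therefore on $\tilde U$. Since $|X|_g\leq|X|_G$, this gives the bounds on $g$, and also
$$
|\xi|_g^2\leq\sum_j|z^j|\,|\xi|_g|\partial_j|_g\leq Cr\,.
$$
The fields $z^i\partial_j$ span $TE$. So $g|_E=\rho\,g_{FS}$, with $\rho\leq C$ and $\int_E\rho\to0$. Morrey's inequality, applied to distance functions, bounds the diameter by $C\|\rho^{1/2}\|_{L^3}$, which tends to $0$.
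\end{proof}

\begin{lemma}\label{approx}
There are smooth pluriclosed metrics $g^\varepsilon$ and $(2,0)$-forms $\beta^\varepsilon$ on $M'$, with the same tensor $T^0$, which converge locally smoothly to $(g(\tau),\beta(\tau))$ on $M'\setminus\{0\}$. On $U$ they satisfy, uniformly in $\varepsilon$,
$$
C^{-1}g_e\leq g^\varepsilon\leq Cr^{-2}g_e\,,\qquad|\beta^\varepsilon|_{g^\varepsilon}\leq C\,,\qquad|\xi|^2_{g^\varepsilon}\leq Cr^{1/2}\,.
$$
\end{lemma}
\begin{proof}
Let $\gamma=-\sqrt{-1}\,\beta_{12}\,dz^1\wedge dz^2$. The condition $T^0=0$ means that $\Omega=\omega+\gamma+\bar\gamma$ is closed on $\tilde U$. Let $\alpha=\frac{\sqrt{-1}}{4\pi}(\bar\partial-\partial)\log r^2$. For $t<\tau$, Stokes' theorem gives
$$
\int_{\{r=s\}}\Omega\wedge\alpha=\int_E\omega+\int_{\{0<r<s\}}\Omega\wedge d\alpha\,.
$$
The last term is the average area of the linear discs of radius $s$ through $0$. It is at most $Cs$, because $|\xi|_g^2\leq Cr$. The left-hand side is a constant times $s^2$ times the mean of $|Y|_g^2$ over the sphere, where $Y$ is a Euclidean unit $(1,0)$-vector tangent to it. Letting $t\to\tau$ and using the bound on $\xi$ again, we find at time $\tau$
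\begin{equation}\label{mass}
\int_{\{r<s\}}\tr_{g_e}g\;dV_{g_e}\leq Cs^3\,.
\end{equation}

Since $|\Omega(\tau)|_{g_e}\leq Cr^{-2}$, this form is closed across $0$ as a current. We convolve it with a standard mollifier at scale $\varepsilon$, and we define $(g^\varepsilon,\beta^\varepsilon)$ on $\{r<3/4\}$ as the components of the result. The lower bound on the metric is preserved. So is the inequality $|\beta_{12}|\leq C(\det g)^{1/2}$, by concavity of $\det^{1/2}$.

For $r\leq2\varepsilon$, \eqref{mass} gives $\tr_{g_e}g^\varepsilon\leq C\varepsilon^{-1}\leq Cr^{-1}$, which implies the remaining bounds. For $r\geq2\varepsilon$, Lemma \ref{fields} and \eqref{mass} give $\tr_{g_e}g^\varepsilon\leq C\min\{r^{-2},\varepsilon^{-4}r^3\}$. Therefore
$$
|\xi|^2_{g^\varepsilon}\leq Cr+C\varepsilon^2\tr_{g_e}g^\varepsilon\leq Cr+C\min\{\varepsilon^2r^{-2},\varepsilon^{-2}r^3\}\leq Cr^{1/2}\,.
$$
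Finally, on $\{1/4\leq r\leq1/2\}$ the mollified form differs from $\Omega(\tau)$ by $d\lambda^\varepsilon$, with $\lambda^\varepsilon\to0$ smoothly. Cutting off $\lambda^\varepsilon$ glues the two closed forms without affecting the estimates.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{Thsurf}$]
Fix metrics $\hat g$ on $M'$ and $\hat G$ on $\mathcal E$. We run the flow from $(g^\varepsilon,\beta^\varepsilon)$, with time reset to $0$. All constants below are independent of $\varepsilon$.

By \eqref{traces} and the extension criterion, the solutions exist on a common interval $[0,t_1]$ and satisfy $g\geq c\,\hat g$ there. Formula \eqref{bochner}, applied to the identity map $(\mathcal E,\hat G)\to(\mathcal E,G)$, then gives
$$
\square\log\tr_{\hat G}G\leq C\,.
$$
Let $\ell$ be a smooth function on $M'\setminus\{0\}$ equal to $\log r^2$ on $U$. It is plurisubharmonic on $U$, so $\square\ell\leq C$. By Lemma \ref{approx} and the maximum principle, $\tr_{\hat G}G\leq Ce^{-\ell}$.

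The holomorphic section $\xi^{\otimes4}\otimes\partial_j$ is therefore bounded on $\partial U$. It is bounded at $t=0$ by Lemma \ref{approx}, hence on $U\times[0,t_1]$. As in Lemma \ref{fields} we deduce
\begin{equation}\label{radial}
|\xi|_g^5\leq Cr\,.
\end{equation}
Let $s=e^{\ell/5}$. Since $\xi(\ell)=1$, \eqref{radial} gives $|\partial\ell|_g^2\geq c/s$ on $U$. The function $\Lambda=5\log(s+t^2)$ is increasing and convex in $\ell$, and on $U\setminus\{0\}$
$$
\square\Lambda\leq\frac{10\,t}{s+t^2}-\frac{c\,t^2}{5(s+t^2)^2}\leq C\,.
$$
The bound $\square\Lambda\leq C$ is clear outside $U$, and $\Lambda=\ell$ at $t=0$. We apply the maximum principle to $\log\tr_{\hat G}G+\Lambda+\delta\ell$ and let $\delta\to0$. This yields
$$
\tr_{\hat G}G\leq C(s+t^2)^{-5}\,.
$$
By Lemma \ref{calabi}, a subsequence of the solutions converges locally smoothly on $(M'\times[0,t_1])\setminus\{(0,0)\}$. The limit is a smooth pluriclosed flow on $M'$ for $t>0$, and it equals $g(\tau)$ at $t=0$ away from the origin. We shift its time by $\tau$, and i) follows.

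For ii), let $d_t$ be the distance of $g(t)$, pulled back to $M$ when $t>\tau$. Let $d_t^\rho$ be the pseudodistance obtained by giving length zero to the paths inside $\{r\leq\rho\}$. By i), $d_t^\rho$ converges uniformly to the same limit $d_\tau^\rho$ as $t\to\tau$ from either side. Moreover
$$
d_t^\rho\leq d_t\leq d_t^\rho+{\rm diam}_{d_t}\{r\leq\rho\}\,.
$$
Integrating along radial segments, Lemma \ref{fields} and \eqref{radial} bound the last term by $C\rho^{1/5}+o(1)$ as $t\to\tau$. Hence $d_t$ converges uniformly to a continuous pseudodistance $d$. It vanishes on $E\times E$. It is positive on every other pair of distinct points, because $d\geq d_\tau^\rho$ for all $\rho$. So $d$ is a continuous distance on the compact space $M'$, and it induces its topology. This proves ii).

We now repeat the argument on $M'$. Each step decreases $b_2$, so after finitely many steps we reach a minimal surface, where the flow exists for all time.
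\end{proof}

\end{document}
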